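\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem*{remark*}{Remark}

\begin{document}

\title[GWP for the hyperbolic NLS on almost every torus]{Small mass global well-posedness for the cubic hyperbolic Schr\"odinger equation on almost every two-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The periodic initial value problem for the hyperbolic Schr\"odinger equation
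\[
i\partial_tu+(\partial_x^2-\partial_y^2)u=\pm|u|^2u
\]
is shown to be globally well-posed for data of small mass in $H^s$, $s>0$, on almost every flat two-torus and on rectangular tori of almost every aspect ratio. So far this was known for a countable family of tori. The hyperbolic-elliptic Davey-Stewartson systems are covered as well. The proof rests on an $L^4$-Strichartz estimate with logarithmic loss and explicit dependence on the Diophantine properties of the torus, which is derived from a monotonicity property of Gaussian windows.
\end{abstract}

\maketitle

\section{Introduction}

Along with its elliptic counterpart, the cubic hyperbolic Schr\"odinger equation
\begin{equation}\tag{HNLS}\label{HNLS}
i\partial_tu+(\partial_x^2-\partial_y^2)u=\pm|u|^2u
\end{equation}
is a basic model for weakly nonlinear wave trains in two space dimensions. Here $u$ is the complex envelope of the wave train. The equation was derived in 1968 by Zakharov~\cite{Z} for gravity waves on deep water. In finite depth the envelope is coupled to a mean flow, and one obtains the hyperbolic-elliptic systems of Davey and Stewartson~\cite{DS},
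\begin{equation}\tag{DS}\label{DSeq}
i\partial_tu+(\partial_x^2-\partial_y^2)u=\nu_1|u|^2u+\nu_2\,u\,\frac{\partial_x^2}{\partial_x^2+\nu_3\partial_y^2}|u|^2,\qquad \nu_1,\nu_2\in\R,\quad\nu_3>0.
\end{equation}
A survey is given in~\cite{SW}. Smooth solutions of~\eqref{HNLS} conserve the mass $\int|u|^2\,dxdy$ and the energy
$$\int|\partial_xu|^2-|\partial_yu|^2\pm\tfrac12|u|^4\,dxdy.$$
The quadratic part of the energy has no sign, so it is of no help in continuing solutions, however small they are. This leaves the mass, which is invariant under the scaling $u\mapsto\lambda u(\lambda x,\lambda y,\lambda^2t)$ and hence critical.

On $\R^2$ the $L^4$-Strichartz estimate holds without loss, and data of small mass lead to global solutions, see Ghidaglia and Saut~\cite{GS}. Deng, Fan, and Zhao~\cite{DFZ} proved the same on $\R\times\T$. The periodic problem is harder. On the square torus the symbol of $\partial_x^2-\partial_y^2$ vanishes along two lattice lines, and the $L^4$-estimate loses a quarter of a derivative~\cite{GT,W}. Local well-posedness holds there for $s>\frac12$ by work of Wang~\cite{W} and Godet~\cite{G}, while Shen and Wang~\cite{ShW} found norm inflation at lower regularity. Liu and Zheng~\cite{LZ} reached $s>0$, locally in time, for those systems~\eqref{DSeq} whose multiplier vanishes on the two lines. On irrational tori the decoupling theorems of Bourgain and Demeter~\cite{BD} and of Guth, Maldague, and Oh~\cite{GMO} apply. They lose at least a factor $N^\e$ at frequency $N$, which is too much for a global argument based on the mass.

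Herr and Kwak~\cite{HK1} showed how small a loss can be tolerated. For the \emph{elliptic} equation on the square torus they used the Szemer\'edi-Trotter theorem to prove a lossless $L^4$-estimate on time intervals of length $1/\log N$. As these lengths are not summable over dyadic $N$, global well-posedness for small mass follows. Large data are treated in~\cite{HK2}. Still in the elliptic setting, Wang and Xiong~\cite{WX} studied the endpoint estimate on irrational tori, combining incidence counting with a localization whose errors are controlled by entropy, and an entropy proof of sharp decoupling for the paraboloid in $\R^3$ is given in~\cite{X}. For~\eqref{HNLS}, Liang, Shen, and Wang~\cite[Theorem~1.3, Corollary~1.7]{LSW} obtained the sharp logarithmic estimate and small mass global well-posedness in $H^s$, $s>0$, on quadratic irrational rectangular tori. Their result depends on exact lattice arithmetic. As far as we know, these countably many tori are the only ones on which global well-posedness of~\eqref{HNLS} has been established, even for small smooth data.

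In this paper we prove it for almost every torus. The resonance function then takes arbitrarily small nonzero values, and an exact count of resonances no longer suffices. We avoid incidence geometry altogether. Instead we localize in frequency by Gaussian windows, whose shape is adapted to the direction of each interaction, and narrow them alternately along the two sides of the interacting parallelogram. Each of the two steps has a sign. After a symmetrization, the only remainder is bounded by a multiple of the resonance function, and an elementary lattice point count controls it.

\section{General setting and main results}

Let $\T^2_\Gamma=\R^2/\Gamma$ for a lattice $\Gamma\subset\R^2$. We treat~\eqref{HNLS} and~\eqref{DSeq} together in the form
\begin{equation}\label{eq}
i\partial_tu+(\partial_x^2-\partial_y^2)u=u\,\M(|u|^2),\qquad u(0)=u_0\in H^s(\T^2_\Gamma),
\end{equation}
where $\M$ is any Fourier multiplier whose symbol takes values in $[-1,1]$. For~\eqref{DSeq} this is achieved by multiplying $u$ by a constant. By scaling we assume throughout that $\T^2_\Gamma$ has area $4\pi^2$. The rectangular torus of aspect ratio $\theta>0$ corresponds to
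$$\Gamma_\theta=2\pi(\theta^{\frac12}\Z\times\theta^{-\frac12}\Z).$$

A frequency $(\xi,\zeta)$, dual to $(x,y)$, will be written in the null coordinates $k=(k_1,k_2)=\frac1{\sqrt2}(\xi+\zeta,\xi-\zeta)$. The frequencies of $\T^2_\Gamma$ then form a lattice $\Lambda$ of covolume one. The linear group $U(t)$ multiplies $\widehat{u}_0(k)$ by $e^{-itQ(k)}$, where
$$Q(k)=\xi^2-\zeta^2=2k_1k_2 .$$
The Fourier transform is normalized to be unitary, and $P_E$ is the projection onto the frequencies in $E$. Implicit constants are absolute unless we say otherwise. The torus enters our estimates through the nonincreasing functions
$$\eta(N):=\min\big(\{1\}\cup\{|Q(k)|:k\in\Lambda,\ 0<|k|\le N\}\big),\qquad T(N):=\min\Big(\eta(N),\frac1{\log N}\Big),$$
defined for $N\ge4$. Our result for the linear equation reads as follows.

\begin{theorem}\label{lin}
Let $N\ge4$, $\eta(N)>0$, and $0<T\le1$. If $\supp\widehat{u}_0$ has diameter at most $N$, then
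\begin{equation}\label{Str}
\|U(t)u_0\|^4_{L^4([0,T]\times\T^2_\Gamma)}\lesssim\Big(1+T\log N+\Big(\frac{T}{\eta(N)}\Big)^{\frac12}\Big)\|u_0\|_{L^2}^4 .
\end{equation}
In particular there is no loss on time intervals of length $T(N)$.
\end{theorem}

For the nonlinear problem we use the spaces of Herr, Tataru, and Tzvetkov~\cite{HTT}. Given a compact interval $I$, let $V^2(I)$ consist of the right-continuous functions $\phi$ on $I$ for which
$$\|\phi\|_{V^2}^2:=\sup_{t\in I}|\phi(t)|^2+\sup_{t_0<\dots<t_n}\sum_j|\phi(t_j)-\phi(t_{j-1})|^2$$
is finite. Let $\Theta_0$ be the identity and $\Theta_j=P_{\{|k|>2^j\}}$ for $j\ge1$. For $s>0$ we define $Y(I)$ and $Y^s(I)$ by
$$\|u\|_Y^2:=\sum_{k\in\Lambda}\|e^{itQ(k)}\widehat u(k,t)\|_{V^2}^2,\qquad\|u\|_{Y^s}^2:=\sum_{j\ge0}4^{js}\|\Theta_ju\|_Y^2 .$$
Accordingly $H^s$ carries the norm $\|u_0\|^2_{H^s}:=\sum_{j\ge0}4^{js}\|\Theta_ju_0\|_{L^2}^2$, which is equivalent to the usual one. Then $\|U(t)u_0\|_{Y^s}=\|u_0\|_{H^s}$ and $\sup_t\|u(t)\|_{H^s}\le\|u\|_{Y^s}$. An element of $Y^s(I)$ with continuous Fourier coefficients belongs to $C(I,H^s)$. We need two arithmetic conditions:
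\begin{gather}
\sum_{j\ge2}T(2^j)=\infty,\tag{D}\label{D}\\
\inf_{N\ge4}N^\e\eta(N)>0\quad\text{for every }\e>0.\tag{R}\label{Roth}
\end{gather}

\begin{theorem}\label{gwp}
There is an absolute constant $\delta>0$ with the following property. Assume~\eqref{D}, and let $s>\frac32$. If~\eqref{Roth} holds too, let $s>0$. Then for every $u_0\in H^s(\T^2_\Gamma)$ with $\|u_0\|_{L^2}\le\delta$ there is a unique solution $u\in C(\R,H^s)$ of~\eqref{eq} which belongs to $Y^s(I)$ for all compact intervals $I$. Its mass is conserved, and $u_0\mapsto u\in C(I,H^s)$ is Lipschitz continuous on $H^s$-bounded sets of such data.

If $\inf_{N\ge4}\eta(N)\log N>0$ and $0<s\le2$, then with $C=C(\Gamma,s)$
\begin{equation}\label{growth}
\|u(t)\|_{H^s}\le(2+\|u_0\|_{H^s})^{Ce^{C|t|}} .
\end{equation}
\end{theorem}

These hypotheses are generic.

\begin{theorem}\label{ae}
Conditions~\eqref{D} and~\eqref{Roth} hold for $\Gamma_\theta$ for Lebesgue almost every $\theta>0$, and for Haar almost every lattice $\Gamma$. On these tori~\eqref{eq} is therefore globally well-posed for small mass in every $H^s$, $s>0$. If $\theta$ is irrational and its $n$-th partial quotient is $O(n)$, then $\inf_{N\ge4}\eta(N)\log N>0$ for $\Gamma_\theta$.
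\end{theorem}

The last condition implies both~\eqref{D} and~\eqref{Roth}. It is satisfied by all badly approximable $\theta$, in particular by all quadratic irrationals, and also by $\theta=e$.

\section{Gaussian windows and the resonance function}

Four frequencies interact in the $L^4$-norm if they are the vertices $k$, $k+a$, $k+b$, $k+a+b$ of a parallelogram, which we denote by $\Pi=(k,a,b)$. Products over $v\in\Pi$ run over these four vertices with multiplicity, and $f(\Pi):=\prod_{v\in\Pi}f(v)$. The resonance function is
\begin{equation}\label{res}
Q(k)-Q(k+a)-Q(k+b)+Q(k+a+b)=2B(a,b),
\end{equation}
where $B(a,b):=a_1b_2+a_2b_1$. Let $\vt(a)\in\R/\pi\Z$ be the angle of the line $\R a$ with the $k_1$-axis, and put $\vt(0):=0$. Then
\begin{equation}\label{angle}
|B(a,b)|=|a||b|\,|\sin(\vt(a)+\vt(b))| .
\end{equation}

No lattice is involved in this section. We fix a finitely supported function $p:\R^2\to[0,\infty)$ with $\sum_kp(k)=1$ and set $g=\sqrt p$. For a positive definite symmetric matrix $S$ let
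$$\gamma_S(z):=\frac{\sqrt{\det S}}{2\pi}e^{-\frac12z\cdot Sz},\qquad p_S(z):=\sum_kp(k)\gamma_S(z-k),$$
and
$$H_S(v,w):=\int_{\R^2}\frac{\gamma_S(z-v)\gamma_S(z-w)}{p_S(z)}\,dz .$$
Deforming $S$ is in the spirit of the heat flow method of Bennett, Carbery, and Tao~\cite{BCT} and of Eldan's stochastic localization~\cite{E}. The monotonicity we need is the classical data processing inequality for the $\chi^2$-divergence.

\begin{lemma}\label{mono}
$H_S(v,w)$ is continuously differentiable in $S$, and $H_{\e S}(v,w)\to1$ as $\e\to0$. If $S'\ge S$, then $H_{S'}-H_S$ is a positive semidefinite kernel.
\end{lemma}

\begin{proof}
For a fixed $k\in\supp p$ we have $p_S(z)\ge p(k)\gamma_S(z-k)$. So the integrand has a Gaussian majorant, locally uniformly in $S$, and a derivative in $S$ only costs a factor $O(1+|z|^2)$. Replacing $S$ by $\e S$ amounts to multiplying $v$, $w$, and the points of $\supp p$ by $\sqrt\e$. The first two claims thus follow by dominated convergence.

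If $S'\ge S$, then $\gamma_S=\gamma_{S'}*\nu$, where $\nu$ is the centered, possibly degenerate Gaussian probability measure with covariance $S^{-1}-S'^{-1}$. For real $c_j$ let $F_S=\sum_jc_j\gamma_S(\cdot-v_j)$. By Cauchy-Schwarz
$$\frac{F_S^2}{p_S}=\frac{(F_{S'}*\nu)^2}{p_{S'}*\nu}\le\frac{F_{S'}^2}{p_{S'}}*\nu .$$
Integration gives $\sum c_ic_jH_S(v_i,v_j)\le\sum c_ic_jH_{S'}(v_i,v_j)$.
\end{proof}

For the rest of the section, $\Pi=(k,a,b)$ has its vertices in $\supp p$ and satisfies $(a,b)\ne(0,0)$. We attach to it the weight
$$W_\Pi(S):=\int_{\R^2}\prod_{v\in\Pi}\gamma_S(z-v)^{\frac12}\,\frac{dz}{p_S(z)},$$
which is symmetric in $a$ and $b$. Let $z_\Pi=k+\frac{a+b}2$ be the center and $q(S)=a\cdot Sa+b\cdot Sb$. Completing squares gives
\begin{equation}\label{W}
W_\Pi(S)=e^{-\frac14a\cdot Sa}H_S\big(k+\tfrac a2,k+b+\tfrac a2\big)=e^{-\frac14q(S)}H_S(z_\Pi,z_\Pi).
\end{equation}
We integrate over the size of the window and define, for $\e>0$,
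$$L_\Pi(S):=\int_\e^\infty W_\Pi(\lambda S)\,\frac{d\lambda}\lambda .$$
Let $\K$ be the convex set of symmetric matrices with eigenvalues in $[\frac15,4]$. For $r>0$, let $m_r(v)$ be the $p$-mass of the half-open square of the grid $r\Z^2$ that contains $v$.

\begin{lemma}\label{lip}
The integral defining $L_\Pi$ converges. There is an absolute $c>0$ such that, uniformly in $\e$,
$$|L_\Pi(S)-L_\Pi(S')|\lesssim\|S-S'\|\,G(\Pi)\qquad\text{for }S,S'\in\K,$$
where
$$G(\Pi):=\int_0^\infty\frac{|a|^2+|b|^2}{r^2}\,e^{-c(|a|^2+|b|^2)/r^2}\prod_{v\in\Pi}m_r(v)^{-\frac14}\,\frac{dr}r .$$
\end{lemma}

\begin{proof}
We first show that for $S\in\K$
\begin{equation}\label{Wbound}
W_\Pi(r^{-2}S)\lesssim e^{-c(|a|^2+|b|^2)/r^2}\prod_{v\in\Pi}m_r(v)^{-\frac14}.
\end{equation}
By dilation we may take $r=1$. Keeping only those terms of $p_S$ which come from the square containing $v$, we get
$$p_S(z)\ge m_1(v)\gamma_S(z-v)e^{-C(1+|z-v|)} .$$
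We insert the geometric mean of these four bounds into the definition of $W_\Pi$. Since $\prod_{v\in\Pi}\gamma_S(z-v)^{\frac14}=e^{-\frac18q(S)}\gamma_S(z-z_\Pi)$, this yields
$$W_\Pi(S)\lesssim e^{-\frac18q(S)+C(|a|+|b|)}\prod_{v\in\Pi}m_1(v)^{-\frac14}\int\gamma_S(z)e^{C|z|}dz ,$$
and~\eqref{Wbound} follows. Because $m_r(v)\ge p(v)>0$, the function $W_\Pi(\lambda S)$ decays exponentially as $\lambda\to\infty$.

By Lemma~\ref{mono}, $h(S):=H_S(z_\Pi,z_\Pi)$ is nondecreasing in $S$. If $X$ is symmetric and $-S\le X\le S$, then $Dh(S)[S\pm X]\ge0$, which means $|Dh(S)[X]|\le Dh(S)[S]$. Also $|q(X)|\le q(S)$. Hence~\eqref{W} gives
$$|DW_\Pi(S)[X]|\le e^{-\frac14q(S)}\big(Dh(S)[S]+\tfrac14q(S)h(S)\big)=DW_\Pi(S)[S]+\tfrac12q(S)W_\Pi(S).$$
We apply this to $(\lambda S,\lambda X)$ with $S\in\K$. The first term on the right becomes $\lambda\partial_\lambda W_\Pi(\lambda S)$, so that
$$\int_\e^\infty|DW_\Pi(\lambda S)[\lambda X]|\,\frac{d\lambda}\lambda\le-W_\Pi(\e S)+\frac{q(S)}2\int_\e^\infty W_\Pi(\lambda S)\,d\lambda\lesssim G(\Pi).$$
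In the last step we dropped the negative term and used~\eqref{Wbound} with $\lambda=r^{-2}$. It remains to integrate along the segment from $S$ to $S'$, taking $X=(S'-S)/(5\|S'-S\|)$.
\end{proof}

We come to the central estimate. Let $\mu>0$ and $\D=\supp p-\supp p$. For $A\in2^\Z$ define
$$\omega(A):=\max_{\substack{a\in\D\\A\le|a|<2A}}\ \sum_{\substack{b\in\D,\ |b|\le|a|\\|B(a,b)|\le2\mu}}\min\Big(1,\frac\mu{|a||b|}\Big).$$
Here the term $b=0$ counts as $1$, and $\omega(A)=0$ if there is no such $a$. The gain over a plain count of nearly resonant $b$ lies in the factor $\mu/(|a||b|)$.

\begin{prop}\label{sector}
Let $\sum'$ denote the sum over all $\Pi=(k,a,b)$ with $|B(a,b)|\le\mu$, $a\neq0$, and $\frac12|a_1|\le|a_2|\le2|a_1|$. Then
$$\sum\nolimits'g(\Pi)\lesssim\sum_{A\in2^\Z}\omega(A).$$
\end{prop}

\begin{proof}
Let $E_\vt$ be the orthogonal projection of $\R^2$ onto the line spanned by $(-\sin\vt,\cos\vt)$. Thus $E_{\vt(a)}a=0$. We put
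$$S_\vt:=E_\vt+E_{-\vt}=2\diag(\sin^2\vt,\cos^2\vt).$$
Fix an even Lipschitz function $\psi:\R/\pi\Z\to[0,1]$ which equals $1$ for $\frac12\le|\tan\vt|\le2$ and is supported in $\frac13\le|\tan\vt|\le3$. On its support, all matrices between $S_\vt$ and $2S_\vt$ belong to $\K$. Define
\begin{align*}
\alpha_\Pi(\vt)&:=\psi(\vt)\big(L_\Pi(S_\vt+E_\vt)-L_\Pi(S_\vt)\big),\\
\beta_\Pi(\vt)&:=\psi(\vt)\big(L_\Pi(2S_\vt)-L_\Pi(2S_\vt-E_\vt)\big),
\end{align*}
both being zero outside $\supp\psi$. Since $S_{-\vt}=S_\vt$ and $2S_\vt-E_{-\vt}=S_\vt+E_\vt$, we have
\begin{equation}\label{split}
-\alpha_\Pi(\vt)-\beta_\Pi(-\vt)=\psi(\vt)\int_\e^{2\e}W_\Pi(\lambda S_\vt)\,\frac{d\lambda}\lambda\longrightarrow\psi(\vt)\log2\qquad(\e\to0)
\end{equation}
by Lemma~\ref{mono}.

\emph{Step 1: Positivity.} The function $\chi(x)=\max(0,2-|x|/\mu)$ has a nonnegative Fourier transform. We write $w(\Pi)=g(\Pi)\chi(B(a,b))$ and claim that
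\begin{equation}\label{pos}
\sum_\Pi w(\Pi)\alpha_\Pi(\vt(a))\ge0\qquad\text{and}\qquad\sum_\Pi w(\Pi)\beta_\Pi(\vt(a))\ge0 .
\end{equation}
The terms with $a=0$ vanish. Fix $a\ne0$, write $k'=k+b$, and consider positive definite matrices $S$ and $S'=S+\lambda E_{\vt(a)}$. Then $a\cdot S'a=a\cdot Sa$. By~\eqref{W} and Lemma~\ref{mono},
$$W_\Pi(S')-W_\Pi(S)=e^{-\frac14a\cdot Sa}(H_{S'}-H_S)\big(k+\tfrac a2,k'+\tfrac a2\big)$$
is a positive semidefinite kernel in $(k,k')$. Integrating in $\lambda$, we see that the same is true for $\alpha_\Pi(\vt(a))$ and $\beta_\Pi(\vt(a))$. It is also true for $\chi(B(a,k')-B(a,k))$, and by Schur's product theorem for the products. Testing these against the vector $(g(k)g(k+a))_k$ and summing over $a$ proves~\eqref{pos}.

\emph{Step 2: Symmetrization.} Both $w(\Pi)$ and the function $\beta_\Pi$ are unchanged if $a$ and $b$ are exchanged. So we may replace $\vt(a)$ by $\vt(b)$ in the second inequality of~\eqref{pos}. Together with the first one this gives
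\begin{equation}\label{sym}
\sum_\Pi w(\Pi)\big(-\alpha_\Pi(\vt(a))-\beta_\Pi(-\vt(a))\big)\le\sum_\Pi w(\Pi)\big(\beta_\Pi(\vt(b))-\beta_\Pi(-\vt(a))\big).
\end{equation}
By Lemma~\ref{lip}, $\beta_\Pi$ is Lipschitz on $\R/\pi\Z$ with a constant $\lesssim G(\Pi)$. In view of~\eqref{angle}, the multiplier on the right is therefore controlled by the resonance function:
$$|\beta_\Pi(\vt(b))-\beta_\Pi(-\vt(a))|\lesssim G(\Pi)\frac{|B(a,b)|}{|a||b|} .$$
The quotient is at most $1$, and it is to be read as $1$ if $a=0$ or $b=0$. Now let $\e\to0$ in the finite sum~\eqref{sym}. Using~\eqref{split}, and the symmetry in $a$ and $b$ once more, we arrive at
\begin{equation}\label{rem}
\sum\nolimits'g(\Pi)\lesssim\sum_{\substack{\Pi:\ |b|\le|a|\\|B(a,b)|\le2\mu}}\min\Big(1,\frac\mu{|a||b|}\Big)g(\Pi)G(\Pi).
\end{equation}

\emph{Step 3: The remainder.} Let $\rho_r=p\,m_r^{-\frac12}$ on $\supp p$ and $\rho_r=0$ elsewhere. Then
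$$2g(\Pi)\prod_{v\in\Pi}m_r(v)^{-\frac14}\le\rho_r(k)\rho_r(k+a)+\rho_r(k+b)\rho_r(k+b+a).$$
Both terms on the right have the same sum over $k$, and this sum does not depend on $b$. Hence the part of~\eqref{rem} with $A\le|a|<2A$ is bounded by a constant times
$$\omega(A)\int_0^\infty\frac{A^2}{r^2}e^{-cA^2/r^2}\sum_{|k-k'|<2A}\rho_r(k)\rho_r(k')\,\frac{dr}r .$$
The sum of $\rho_r$ over a grid square is the square root of its mass. Each square has $\lesssim(1+A/r)^2$ squares within distance $2A$, and the total mass is one. By Cauchy-Schwarz the inner sum is $\lesssim(1+A/r)^2$, so the integral is $\lesssim1$.
\end{proof}

\section{The linear equation}

In this section $N\ge4$ is fixed and $\eta=\eta(N)>0$. All we need to know about the lattice is the following count.

\begin{lemma}\label{count}
Let $\Omega=-\Omega\subset\R^2$ be compact and convex. Then
$$\#\{k\in\Lambda\cap\Omega:0<|k|\le N\}\lesssim|\Omega|+\big(\eta^{-1}\max_\Omega|Q|\big)^{\frac12}.$$
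\end{lemma}

\begin{proof}
If these points span $\R^2$, their convex hull is a lattice polygon of area at least $\frac12$ inside $\Omega$. By Pick's theorem it contains $\lesssim|\Omega|$ lattice points. Otherwise the set is empty or equal to $\{jv:0<|j|\le J\}$ with $v\in\Lambda$, $0<|v|\le N$. In that case $J^2\eta\le|Q(Jv)|\le\max_\Omega|Q|$.
\end{proof}

\begin{prop}\label{energy}
Let $\mu\ge1$, and let $f:\Lambda\to[0,\infty)$ have a support of diameter at most $N$. Then
\begin{equation}\label{E}
\sum_{\Pi:\ |B(a,b)|\le\mu}f(\Pi)\lesssim\big(\mu+(\mu/\eta)^{\frac12}+\log N\big)\|f\|_{\ell^2}^4 .
\end{equation}
\end{prop}

\begin{proof}
Only sides with $|a|,|b|\le N$ occur. We distinguish cases according to their coordinates.

\emph{Case 0:} $a=0$ or $b=0$. These terms contribute at most $2\|f\|_{\ell^2}^4$. In all other terms the four coordinates of $a$ and $b$ are nonzero, because $\eta>0$.

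\emph{Case 1:} $|a_1|>2|b_1|$ and $|b_2|>2|a_2|$. Here $\frac34|a_1b_2|\le|B(a,b)|\le\mu$. Both diagonals $d=b\pm a$ therefore satisfy
$$|d_1d_2|\le3\mu,\qquad|a_1|\le2|d_1|,\qquad|a_2|\le|d_2| .$$
By Lemma~\ref{count}, a given diagonal leaves $\lesssim\mu+(\mu/\eta)^{\frac12}$ choices for $a$. The desired bound follows from
$$2f(\Pi)\le f(k)^2f(k+a+b)^2+f(k+a)^2f(k+b)^2 .$$

\emph{Case 2:} $|b_1|\le2|a_1|$ and $|b_2|\le2|a_2|$. We use a Whitney decomposition in both null coordinates, as Lee~\cite{L} and Vargas~\cite{V} did for the restriction problem. Let $A_1,A_2\in2^\Z$, and tile the plane by half-open rectangles of size $\frac14A_1\times\frac14A_2$. Given $a$ with $A_i\le|a_i|<2A_i$, we label each $k$ by the tile $R\ni k$, the tile $R'\ni k+a$, and the integer $\lfloor B(a,k)/\mu\rfloor$. In the present case the labels of $k$ and $k+b$ determine each other up to $O(1)$ possibilities. By $2xy\le x^2+y^2$, the contribution of $a$ is therefore
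$$\lesssim\sum_{\text{labels }\ell}\Big(\sum_{k\text{ with label }\ell}f(k)f(k+a)\Big)^2 .$$
We expand the squares and sum over $a$. This bounds Case 2 by a constant times $\sum_{A_1,A_2}\sum_{R,R'}\Sigma(R,R')$, where $\Sigma(R,R')$ is the sum of $f(\Pi)$ over all $\Pi$ with
$$k,k+b\in R,\qquad k+a,k+a+b\in R',\qquad A_i\le|a_i|<2A_i,\qquad|B(a,b)|\le\mu .$$
We keep only the pairs with $\Sigma(R,R')\ne0$. For them $A_i\le N$, and
$$\tfrac12A_i\le|v_i-v_i'|\le\tfrac52A_i\qquad\text{for all }v\in R,\ v'\in R' .$$
So $R$ and $R'$ are disjoint, and the sets $R\times R'$, for all $A_1,A_2$ together, have bounded overlap. With $f_R=f1_R$ we conclude that $\sum\|f_R\|_{\ell^2}^2\|f_{R'}\|_{\ell^2}^2\lesssim\|f\|_{\ell^2}^4$. It thus suffices to prove
\begin{equation}\label{pair}
\Sigma(R,R')\lesssim\big(\mu+(\mu/\eta)^{\frac12}+\log N\big)\|f_R\|_{\ell^2}^2\|f_{R'}\|_{\ell^2}^2 .
\end{equation}

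The map $\Phi(k)=(\lambda k_1,\lambda^{-1}k_2)$ with $\lambda=(A_2/A_1)^{\frac12}$ preserves $Q$, $B$, and area. It sends the sides $a$ under consideration into the sector of Proposition~\ref{sector}. We apply that proposition with
$$p\circ\Phi=\frac{f_R^2}{2\|f_R\|_{\ell^2}^2}+\frac{f_{R'}^2}{2\|f_{R'}\|_{\ell^2}^2}$$
and obtain $\Sigma(R,R')\lesssim\|f_R\|_{\ell^2}^2\|f_{R'}\|_{\ell^2}^2\sum_A\omega(A)$.

Every nonzero $v\in\D$ is the image under $\Phi$ of a lattice point of length at most $N$. Hence
$$\eta\le|Q(v)|\le|v|^2\lesssim A_1A_2\le N^2 .$$
The number of $A$ with $\omega(A)\ne0$ is therefore $\lesssim\log N+\log(1/\eta)\lesssim\log N+(\mu/\eta)^{\frac12}$. This accounts for the terms $b=0$ in $\sum_A\omega(A)$.

For the other terms let $A\le|a|<2A$ and $\frac r2<|b|\le r$ with a dyadic $r\le2A$, and put $\kappa=\min(1,\frac\mu{Ar})$. The convex set $\{b:|b|\le r,\ |B(a,b)|\le2\mu\}$ has area $\lesssim r^2\kappa$, and $|Q|\le r^2$ on it. By Lemma~\ref{count}, applied to its preimage under $\Phi$, it contains $\lesssim r^2\kappa+r\eta^{-\frac12}$ nonzero points of $\D$. Each $b$ in the shell has a weight $\lesssim\kappa$. Summing over $A\ge\frac r2$ first, we find that the terms $b\neq0$ contribute at most a constant times
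\begin{align*}
\sum_r\sum_{A\ge r/2}\Big(r^2\kappa^2+\frac{r\kappa}{\sqrt\eta}\Big)
&\lesssim\sum_{r^2\le\mu}\Big(r^2+\frac r{\sqrt\eta}\Big)\Big(1+\log\frac\mu{r^2}\Big)+\sum_{r^2>\mu}\Big(\frac{\mu^2}{r^2}+\frac\mu{r\sqrt\eta}\Big)\\
&\lesssim\mu+(\mu/\eta)^{\frac12}.
\end{align*}
This proves~\eqref{pair}.

Every remaining parallelogram falls under Case 1 or Case 2 after $a$ and $b$ are exchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lin}]
The function $\phi(t)=(2\sin(t/2)/t)^2$ is nonnegative and $\gtrsim1$ on $[0,1]$. Its Fourier transform is bounded and supported in $[-1,1]$. With $f=|\widehat u_0|$ we obtain from~\eqref{res}
$$\int_0^T\|U(t)u_0\|_{L^4}^4dt\lesssim\int_\R\phi(t/T)\|U(t)u_0\|_{L^4}^4dt\lesssim T\sum_{\Pi:\ |B(a,b)|\le1/T}f(\Pi).$$
Now~\eqref{Str} is a consequence of~\eqref{E} with $\mu=1/T$.
\end{proof}

\begin{remark*}
The lossless estimate on intervals of length $1/\log N$ holds on $\T^2_\Gamma$, with a constant independent of $N$, if and only if $\inf_{N\ge4}\eta(N)\log N>0$.
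\end{remark*}

Sufficiency is contained in Theorem~\ref{lin}. For necessity take $v\in\Lambda$ with $0<|v|\le N$, and let $\widehat u_0$ be the indicator function of $\{v,2v,\dots,Jv\}$. If $TJ^2|Q(v)|\le\frac12$, then for $0\le t\le T$ we have $|U(t)u_0|\gtrsim J$ on a set of measure $\gtrsim1/J$. The left side of~\eqref{Str} is then $\gtrsim TJ\|u_0\|_{L^2}^4$. Choose $T=1/\log(N^2)$ and $J=\lceil C\log N\rceil$ with a large constant $C$. For large $N$ this contradicts the estimate at diameter $N^2$, unless $|Q(v)|>(2TJ^2)^{-1}\gtrsim(C^2\log N)^{-1}$.

\section{The nonlinear equation}

We begin with two known properties of $Y(I)$, compare~\cite[Section~2]{HTT}. Let $I=[t_0,t_1]$. Duhamel integrals are understood coefficientwise.

\begin{lemma}\label{transfer}
\begin{itemize}
\item[(a)] Let $E\subset\Lambda$ be finite. If $\|U(t)P_Eu_0\|_{L^4(I\times\T^2_\Gamma)}\le K\|u_0\|_{L^2}$ for all $u_0$, then $\|P_Eu\|_{L^4(I\times\T^2_\Gamma)}\lesssim K\|P_Eu\|_Y$.
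\item[(b)] For $F\in L^1(I\times\T^2_\Gamma)$ we have
$$\Big\|\int_{t_0}^tU(t-t')F(t')dt'\Big\|_Y\lesssim\sup_v\Big|\int_{I\times\T^2_\Gamma}F\,\overline v\Big|,$$
where $v$ has finitely many frequencies and $\|v\|_Y\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
The $V^2$-norm of the $L^2$-valued function $U(-t)P_Eu(t)$ is at most $\|P_Eu\|_Y$. We use the embedding $V^2\subset U^4$ of Koch and Tataru~\cite{KT}, see~\cite[Corollary~2.6]{HHK}. It states that a right-continuous, Hilbert space valued function $\phi$ can be written on $[t_0,t_1)$ as $\sum_nc_n\phi_n$ with $\sum_n|c_n|\lesssim\|\phi\|_{V^2}$, where each $\phi_n$ is a step function whose values $\phi_{n,j}$ satisfy $\sum_j\|\phi_{n,j}\|^4\le1$. Applying the hypothesis on each step gives (a).

For (b) choose partitions of $I$ for finitely many $k$. Let $d_{k,j}$ be the integral of $e^{itQ(k)}\widehat F(k,t)$ over the $j$-th half-open subinterval, and define $v$ by $e^{itQ(k)}\widehat v(k,t)=d_{k,j}$ there. Then $\int F\overline v=\sum|d_{k,j}|^2$ and $\|v\|_Y^2\lesssim\sum|d_{k,j}|^2$. This bounds the variations. They dominate the suprema, since the Duhamel integral vanishes at $t_0$.
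\end{proof}

Let $\Gamma$ and $s$ be as in Theorem~\ref{gwp}, and assume for now that $s\le2$. There are $0<\sigma<\frac s3$ and $C_*=C_*(\Gamma,\sigma)\ge1$ such that
\begin{equation}\label{crude}
\|U(t)u_0\|_{L^4([0,1]\times\T^2_\Gamma)}\le C_*M^\sigma\|u_0\|_{L^2}
\end{equation}
whenever $M\ge2$ and $\supp\widehat u_0$ has diameter at most $2M$. Indeed, for $s>\frac32$ Bernstein's inequality gives this with $\sigma=\frac12$. Under~\eqref{Roth}, Theorem~\ref{lin} gives it for every $\sigma>0$.

Fix a dyadic $N\ge2$ and an interval $I$ of length at most $T(2N)$. We treat all frequencies up to $N$ as a single block. Thus we put $\Delta_N=P_{\{|k|\le N\}}$ and $K_N=1$, while for dyadic $M>N$
$$\Delta_M=P_{\{M/2<|k|\le M\}},\qquad K_M=C_*M^\sigma .$$
By Theorem~\ref{lin}, \eqref{crude}, and Lemma~\ref{transfer}(a),
\begin{equation}\label{L4}
\|P_Eu\|_{L^4(I\times\T^2_\Gamma)}\lesssim K_M\|P_Eu\|_Y\qquad\text{if }M\ge N\text{ and }\operatorname{diam}E\le2M,
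\end{equation}
with an absolute constant. Since $3\sigma<s$, there is $C_0=C_0(\Gamma,s)$ with
\begin{equation}\label{Z}
\|u\|_Z:=\sum_{M\ge N}K_M^3\|\Delta_Mu\|_Y\le\|u\|_Y+C_0N^{3\sigma-s}\|u\|_{Y^s}.
\end{equation}
In particular, for $u\in Y^s$ the series $\sum_M\Delta_Mu$ converges in $L^4$. For $u_1,u_2,u_3\in Y^s$ we therefore have $u_1\M(\overline u_2u_3)\in L^{\frac43}$, and we may define
$$\I(u_1,u_2,u_3)(t):=\int_{t_0}^tU(t-t')\big(u_1\M(\overline u_2u_3)\big)(t')\,dt' .$$

\begin{prop}\label{tri}
With absolute constants, and for each $i\in\{1,2,3\}$ in the first line,
\begin{align}
\|\I(u_1,u_2,u_3)\|_Y&\lesssim\|u_i\|_Y\prod_{l\ne i}\|u_l\|_Z,\label{tri0}\\
\|\I(u_1,u_2,u_3)\|_{Y^s}&\lesssim\sum_{i=1}^3\|u_i\|_{Y^s}\prod_{l\ne i}\|u_l\|_Z .\label{tris}
\end{align}
\end{prop}

\begin{proof}
Let $v$ be as in Lemma~\ref{transfer}(b). As $\M$ is a contraction on $L^2$, the integral $\int u_1\M(\overline u_2u_3)\overline v$ is bounded by the product of the four $L^4$-norms. We decompose the two factors other than $u_i$ into blocks $\Delta_{M'}u_l$ and $\Delta_{M''}u_{l'}$ and set $M=\max(M',M'')$. Following Bourgain~\cite{B}, we then decompose the frequencies of $u_i$ and $v$ into squares of side $M$. Each square of one of these two functions interacts with $O(1)$ squares of the other. By~\eqref{L4} and Cauchy-Schwarz over the squares, the two blocks contribute
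$$\lesssim K_M^2K_{M'}K_{M''}\|\Delta_{M'}u_l\|_Y\|\Delta_{M''}u_{l'}\|_Y\|u_i\|_Y\|v\|_Y .$$
Since $K_M^2K_{M'}K_{M''}\le K_{M'}^3K_{M''}^3$, summation gives~\eqref{tri0}.

Next let $j^-=\max(j-2,0)$ and split $u_i=\Theta_{j^-}u_i+(1-\Theta_{j^-})u_i$. The term with three low factors is annihilated by $\Theta_j$. In each of the others we apply~\eqref{tri0} with a high factor in $Y$. Frequency projections do not increase the $Z$-norm, so
$$\|\Theta_j\I(u_1,u_2,u_3)\|_Y\lesssim\sum_{i=1}^3\|\Theta_{j^-}u_i\|_Y\prod_{l\ne i}\|u_l\|_Z .$$
We multiply by $2^{js}\le16\cdot2^{j^-s}$ and take the $\ell^2$-norm in $j$ to obtain~\eqref{tris}.
\end{proof}

The passage from here to global solutions follows the scheme of Herr and Kwak~\cite{HK1}.

\begin{proof}[Proof of Theorem~\ref{gwp}]
The function $\overline{u(-t)}$ solves an equation of the same type, so we only consider $t\ge0$. Until the last step we keep $s\le2$.

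\emph{Step 1: Local solutions.} Let $\|u_0\|_{L^2}\le\delta$ and $\|u_0\|_{H^s}\le R$ with $R\ge2$. Let $N=N(R)$ be the least dyadic number $\ge2$ with $C_0N^{3\sigma-s}\le\delta/R$. On $I=[0,T(2N)]$ we use the norm
$$\|u\|_X:=\|u\|_Y+\frac\delta R\|u\|_{Y^s}.$$
By~\eqref{Z} we have $\|u\|_Z\le\|u\|_X$. Proposition~\ref{tri} then gives
$$\|\I(u_1,u_2,u_3)\|_X\le C_1\|u_1\|_X\|u_2\|_X\|u_3\|_X$$
with an absolute constant $C_1\ge1$. Moreover $\|U(t)u_0\|_X\le2\delta$. We fix $\delta=(96C_1)^{-\frac12}$. Then $u\mapsto U(t)u_0-i\I(u,u,u)$ maps the ball $\|u\|_X\le4\delta$ into itself and contracts by a factor $\frac12$. Its fixed point lies in $C(I,H^s)$, depends Lipschitz continuously on $u_0$, and satisfies
\begin{equation}\label{four}
\sup_{t\in I}\|u(t)\|_{H^s}\le4R .
\end{equation}

\emph{Step 2: Mass and uniqueness.} Let $u\in Y^s$ be any solution. Its nonlinearity $F$ belongs to $L^{\frac43}$, so its Fourier coefficients are absolutely continuous, and $\partial_t|\widehat u|^2=2\operatorname{Im}(\widehat F\,\overline{\widehat u})$. We sum over $|k|\le M$, integrate in time, and let the dyadic number $M$ tend to infinity. The truncations of $u$ converge in $L^4$, and $\int|u|^2\M(|u|^2)\,dxdy$ is real. Hence the mass is conserved.

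By absolute continuity and dominated convergence in $k$, the $X$-norm of $u$ on $[t_0,t_0+\tau]$ tends to $\|u(t_0)\|_{L^2}+\frac\delta R\|u(t_0)\|_{H^s}$ as $\tau\to0$. For $R\ge\|u(t_0)\|_{H^s}$ this limit is at most $2\delta$. Two solutions that agree at $t_0$ thus lie in the ball of Step~1 on a short interval, and they agree there. This proves uniqueness.

\emph{Step 3: Iteration.} Since the mass is conserved, we can repeat Step~1. By~\eqref{four}, the $n$-th repetition starts with the bound $R_n=4^nR$. With $d=\lceil2/(s-3\sigma)\rceil$ we have $N(R_n)\le2^{nd}N(R)$. The total length of the intervals is therefore at least
$$\sum_{n\ge0}T\big(2^{nd+1}N(R)\big).$$
This series diverges by~\eqref{D} and the monotonicity of $T$. So the solution is global. The number of steps needed to reach a given time depends on $u_0$ only through $R$, which yields the Lipschitz continuity.

Suppose that $\inf\eta(N)\log N>0$, and take $R=2+\|u_0\|_{H^s}$. With constants depending on $\Gamma$ and $s$, the $n$-th interval has length $\gtrsim(n+\log R)^{-1}$. The first $n$ steps then cover a time $\gtrsim\log(1+n/\log R)$. Time $t$ is reached after $n\le Ce^{Ct}\log R$ steps, and~\eqref{growth} follows.

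\emph{Step 4: $s>2$.} Picard iteration in $C(I,H^s)$ gives a local solution. It lies in $Y^s$ because its nonlinearity lies in $L^1(I,H^s)$, and hence it coincides with the global $H^2$-solution. By Young's inequality on the Fourier side,
$$\|u\M(|u|^2)\|_{H^s}\lesssim_{\Gamma,s}\|\widehat u\|_{\ell^1}^2\|u\|_{H^s}\lesssim_{\Gamma,s}\|u\|_{H^2}^2\|u\|_{H^s}.$$
Gronwall's lemma now bounds the $H^s$-norm on bounded time intervals, so the $H^s$-solution is global. Applied to the difference of two solutions, it gives the Lipschitz continuity.
\end{proof}

It remains to verify the arithmetic conditions.

\begin{proof}[Proof of Theorem~\ref{ae}]
The frequencies of $\Gamma_\theta$ are $(\xi,\zeta)=(\theta^{-\frac12}m,\theta^{\frac12}n)$ with $m,n\in\Z$. If $n=0$ and $m\ne0$, then $|Q|\ge\theta^{-1}$. If $n\ne0$, we may assume $m\ge0$ and $n\ge1$, and then
\begin{equation}\label{dio}
|Q|=\theta^{-1}|m-\theta n|(m+\theta n)\ge n|m-\theta n| .
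\end{equation}
Let $\theta$ range over a compact subinterval of $(0,\infty)$, on which the constants may depend, and let $\e$ be small. By~\eqref{dio}, $\eta(N)<\e$ forces $|\theta-m/n|<\e/n^2$ for some $m$ and some $1\le n\lesssim N$. For each $n$ this defines a set of measure $\lesssim\e/n$. Hence
\begin{equation}\label{meas}
\operatorname{meas}\{\eta(N)<\e\}\lesssim\e\log(N/\e).
\end{equation}
The same bound holds for the Haar probability measure on the lattices $\Lambda$ of covolume one. Indeed, by Siegel's theorem~\cite{Si} the mean number of nonzero lattice points in a Borel set equals its area, and $\{|k|\le N,\ |Q(k)|<\e\}$ has area $\lesssim\e\log(N/\e)$.

Let $N=2^j$ and $0<\kappa<1$. With $\e=2^{-\kappa j}$ the bounds~\eqref{meas} are summable in $j$, so~\eqref{Roth} holds almost everywhere by the Borel-Cantelli lemma. With $\e=\kappa/j$, \eqref{meas} and Fatou's lemma show that the set where $\eta(2^j)<\kappa/j$ for all large $j$ has measure $\lesssim\kappa$. For almost every torus there is thus a $\kappa>0$ with $\eta(2^j)\ge\kappa/j$ for infinitely many $j$. For these $j$,
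$$\sum_{j/2<i\le j}T(2^i)\ge\frac j2\,T(2^j)\ge\frac\kappa2 ,$$
which implies~\eqref{D}.

Finally let $\theta$ be irrational, with partial quotients $c_l=O(l)$ and convergent denominators $q_l$. For $q_l\le n<q_{l+1}$ and all $m$, the best approximation property of convergents gives $n|m-\theta n|\ge(c_{l+1}+2)^{-1}$. Since $q_l\ge2^{(l-1)/2}$, we have $l\lesssim1+\log n$. By~\eqref{dio}, $\eta(N)\gtrsim_\theta1/\log N$.
\end{proof}

\section{Open questions}

Our arguments leave the following problems unsolved.

\begin{itemize}
\item[(1)] The square torus: Are smooth solutions of~\eqref{HNLS} with small mass global when the aspect ratio is rational? Then $\eta(N)=0$ for large $N$, and the $L^4$-estimate loses a power of $N$. The interactions within a single null line would apparently have to be treated nonperturbatively.
\item[(2)] Other irrational tori: Can~\eqref{D} be weakened? We do not know whether it holds for $\theta=\pi$ or $\theta=\sqrt[3]2$. It fails when the partial quotients of $\theta$ grow exponentially.
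\item[(3)] Large mass: Can the smallness assumption in Theorem~\ref{gwp} be dropped for~\eqref{HNLS}? For the defocusing elliptic equation this step was taken in~\cite{HK2} by means of an inverse Strichartz theorem. We have no such inverse theorem for~\eqref{Str}.
\end{itemize}

\end{document}
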